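# Singular sets and singular times of mean-convex flows in Riemannian manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a compact subset of a submanifold of codimension at least two in any Riemannian manifold. After an arbitrarily small smooth change of the metric, $K$ is the first singular set of a mean-convex flow of closed hypersurfaces. Later singularities and their times can also be prescribed. In dimension three we prove the converse statements and obtain two characterizations. The singular sets of mean-convex flows are exactly the compact subsets of $C^\infty$ curves. The sets of singular times are exactly the compact sets of upper box dimension zero.

## 1. Introduction

All manifolds and metrics are $C^\infty$. Unless stated otherwise, a *mean-convex flow* in $(X,g)$ is the level set flow of $\partial\Omega$, where $\Omega$ is a compact smooth domain, not necessarily connected, whose boundary has positive mean curvature. Its time slices are the level sets of the arrival time $u$. We write $S\subset X$ for the set of points at which the flow becomes singular, and $T=u(S)$ for the set of singular times. The *first singular set* is $S\cap\{u=\min T\}$.

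### Previous results

Tsiamis [Ts], in analogy with Simon's work on minimal hypersurfaces [Si], proved the following. For every nonempty closed $K\subset\mathbb R^n$ and every $m\ge2$, there are a metric on $\mathbb R^{n+m}$ arbitrarily close to the Euclidean one and an ancient mean-convex flow with first singular set $K\times\{0\}$. These hypersurfaces are noncompact, $K$ lies in a linear subspace, and nothing is prescribed after the first singular time.

In Euclidean $\mathbb R^3$, Chen has prescribed finite first singular sets [Ch1], and degenerate neckpinches at any finite number of successive times [Ch2]. Sun and Xue [SX] record the conjecture that every smooth curve is a singular set. Colding and Minicozzi [CM, Conjecture 1.6] conjectured that the spacetime singular set of a closed Euclidean flow with cylindrical singularities has finitely many components. For generic mean-convex initial data this follows from [DHS]. Miura [Mi] obtained infinitely many singular times, but from a nonsmooth initial surface.

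In the other direction, White [W1] proved that for mean-convex surfaces the spacetime singular set has parabolic dimension at most one, so that $\dim T\le\frac12$. In Euclidean space, Colding and Minicozzi [CM] refined this and placed the neck singularities on Lipschitz curves. Sun, Wang and Xue [SWX] placed them, apart from a zero-dimensional set, locally on $C^{2,\alpha}$ curves.

### New results

Call $\tau:K\to\mathbb R$ *flat* if $|\tau(x)-\tau(x')|\le C_k\,d(x,x')^k$ for every $k$.

**Theorem A.** *Let $\Gamma^n$ be an embedded submanifold without boundary, not necessarily closed or connected, of a Riemannian manifold $(X^{n+m},g)$, where $n\ge1$ and $m\ge2$. Let $K\subset\Gamma$ be nonempty and compact. For each of the following properties and all small $\lambda>0$, there are a metric $g_\lambda$ and a mean-convex flow in $(X,g_\lambda)$ with that property. The tensors $g_\lambda-g$ are supported in a fixed compact set and tend to zero in $C^\infty$ as $\lambda\to0$.*

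*(a) The first singular set is exactly $K$.*

*(b) For any given flat $\tau:K\to(0,\infty)$: $K\subset S$, $u=\lambda\tau$ on $K$, and every point of $S\setminus K$ is isolated in $S$.*

*(c) If $n=1$: the entire singular set $S$ is exactly $K$.*

**Theorem B.** *For every mean-convex flow in a Riemannian three-manifold, $S$ is contained in an embedded one-dimensional $C^\infty$ submanifold, and $T$ has upper box dimension zero.*

**Theorem C.** *(1) For a nonempty compact subset $K$ of a three-manifold $X$, the following are equivalent:*

- *$K$ is the first singular set of a mean-convex flow for some metric on $X$;*
- *$K$ is the entire singular set of a mean-convex flow for some metric on $X$;*
- *$K$ lies in an embedded one-dimensional $C^\infty$ submanifold.*

*In that case the metric can be taken arbitrarily close to any given one.*

*(2) A nonempty compact $T\subset(0,\infty)$ is the set of singular times of a mean-convex flow in some Riemannian three-manifold if and only if it has upper box dimension zero. In that case $T$ is realized by a two-sphere in $\mathbb R^3$, with an arbitrarily $C^\infty$-small, compactly supported perturbation of the Euclidean metric.*

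For example, after a small change of metric, a mean-convex torus can collapse exactly onto any given smooth knot. A smooth mean-convex sphere can have the Cantor set $\{1+\sum_{j\ge1} a_j2^{-j^2}:a_j\in\{0,1\}\}$ as its set of singular times. So the Riemannian version of the finiteness conjecture is false.

Theorem B applies in particular to Euclidean $\mathbb R^3$. We do not settle the two Euclidean conjectures above. Proposition 4.2 treats the noncompact, ancient setting of [Ts].

### Methods

For Theorem A we solve the arrival time equation to infinite order at the intended singular set. The leading term is a family of bowl solitons, as in the neckpinches of [AV]. An algebraic change of the metric then removes the error.

For Theorem B we use improvement of flatness, with an integrability step in the spirit of [AA] and viscosity compactness in the spirit of [Sa]. Higher asymptotics and Whitney extension were applied to singular sets in [SWX]. The main new point is that $q$ nearby singular points force $q$ orders of vanishing in the blow-up (Lemma 6.1). The condition in Theorem C(2) is the one that governs critical values of smooth functions [BN].

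## 2. Arrival times

Where $du\ne0$, put $\nu=\nabla u/|\nabla u|$ and
$$E(u)=E_g(u)=1+|\nabla u|\operatorname{div}\nu=1+\Delta u-\nabla^2u(\nu,\nu).$$
The level sets of $u$ move by mean curvature exactly when $E(u)=0$. They then have mean curvature $1/|\nabla u|>0$.

A continuous $u$ is a *viscosity solution* if the following holds. Whenever $V\in C^2$ and $u-V$ has a local maximum (respectively minimum) at a point, the quantity
$$1+\Delta V-\nabla^2V(e,e)\tag{2.1}$$
is nonnegative (respectively nonpositive) there for some $|e|\le1$, with $e=\nabla V/|\nabla V|$ if $\nabla V\ne0$.

Arrival times are viscosity solutions. Conversely, if $u$ is a viscosity solution near a compact set $\{u\ge0\}$, then $t\mapsto\{u=t\}$, $t\ge0$, is the level set flow of $\{u=0\}$. See [ES, Il].

**Lemma 2.1.** *If $du\neq0$ and $E_g(u)<1$, then the metric $\tilde g=g-E_g(u)\,\nu^\flat\otimes\nu^\flat$ satisfies $E_{\tilde g}(u)=0$.*

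*Proof.* Put $a=1-E_g(u)$. Passing to $\tilde g$ multiplies $\nu$ and $|\nabla u|$ by $a^{-1/2}$, and the volume form by $a^{1/2}$. Hence it multiplies $|\nabla u|\operatorname{div}\nu=-a$ by $a^{-1}$. ∎

## 3. The construction

Call a smooth function $h$ on an open subset of $\Gamma$ *admissible* if, locally uniformly,
$$|\nabla^kh|\le C_{k,\varepsilon}|\nabla h|^{1-\varepsilon}\qquad\text{for all }k\ge1\text{ and }0<\varepsilon<1.$$

**Theorem 3.1.** *Let $D\subset\Gamma$ be a compact smooth domain, possibly without boundary. Let $h$ be admissible near $D$ and positive in its interior, with $h=0$ and $\nabla h\ne0$ on $\partial D$. For small $\lambda$ there are metrics $g_\lambda$ as in Theorem A and mean-convex flows with*
$$S=\{x\in D:\nabla h(x)=0\},\qquad u=\lambda h\ \text{ on }S.$$
*If $D$ is an interval, the initial hypersurface is a sphere.*

### 3.1. The model in a normal fibre

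For $P\in\mathbb R^n$ and $y\in\mathbb R^m$, write $p=|P|$, $r=|y|$ and $\rho=(p^2+r^2)^{1/2}$. In Euclidean space, $P\cdot x+v(y)$ solves $E=0$ if
$$1+\Delta v-\frac{D^2v(\nabla v,\nabla v)}{p^2+|\nabla v|^2}=0.\tag{3.1}$$
The radial solution has $v_r=-p\,\varphi(r/p)$, where $\varphi$ is the slope of the bowl soliton [CSS]. This is the smooth odd solution of
$$\varphi'=(1+\varphi^2)\big(1-(m-1)\varphi/s\big).$$
The ratio $\beta=\varphi(s)/s$ is positive and tends to $\beta_0=1/(m-1)$ as $s\to\infty$.

We need that $\beta$ is a smooth function of $z=s^{-2}$ up to $z=0$. It satisfies
$$2z^2\beta_z=G(z,\beta):=z\beta-(z+\beta^2)\big(1-(m-1)\beta\big),\qquad G_\beta(0,\beta_0)=\beta_0>0.$$
So there is a formal power series solution $\beta_0-z+\cdots$. Let $\hat\beta$ be a smooth function with this Taylor series. In the variable $\xi=1/z$, the difference $e=\beta-\hat\beta$ satisfies $2e_\xi+(\beta_0+o(1))e=O(\xi^{-k})$ for every $k$. Hence $e$ decays faster than any power of $\xi$. Differentiating the equation gives the same for its derivatives, which proves the claim.

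Integrating $\varphi$ and adding the constant $p^2\log p$, we obtain the solution
$$v(P,y)=-\frac{r^2}{2(m-1)}+p^2\big(\log\rho+\omega(P,y)\big),\qquad |v_r|\simeq r.\tag{3.2}$$
Here $\omega$ depends only on $r/p$ and is smooth for $(P,y)\neq0$.

The linearization of (3.1) at $v$ is
$$L_p\phi=\big(A(r/p)\phi_r\big)_r+\frac{m-1}{r}\phi_r+\frac1{r^2}\Delta_{\mathbb S}\phi,\qquad A=\frac1{1+\varphi^2},$$
where $\Delta_{\mathbb S}$ is the Laplacian of $\mathbb S^{m-1}$. In Cartesian coordinates, its second and first order coefficients are smooth for $(P,y)\ne0$ and homogeneous of degrees $0$ and $-1$.

Let $\Sigma^b$ be the Fréchet space of smooth functions on $\mathbb R^m$ with $|\partial^\alpha\phi|\le C_\alpha(1+r)^{b-|\alpha|}$. Put $\gamma_\ell=\ell(\ell+m-2)/(m-1)$. Let $\Sigma_0^b$ be the closed subspace of functions whose spherical harmonic component of degree $\ell$ is $o(r^\ell)$ at the origin whenever $\gamma_\ell<b$.

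**Lemma 3.2.** *If $b>2$ and $b\notin\{\gamma_\ell\}$, then $L_1:\Sigma^b_0\to\Sigma^{b-2}$ is an isomorphism.*

*Proof.* By the open mapping theorem it suffices to prove bijectivity. Let $\Lambda_\ell$ be the ordinary differential operator induced on components of degree $\ell$. Since $A$ is a symbol comparable to $(1+r)^{-2}$,
$$\Lambda_\ell r^b=\big((m-1)(b-\gamma_\ell)+O(r^{-2})\big)r^{b-2}\qquad(r\to\infty).\tag{3.3}$$

*Injectivity.* The solution of $\Lambda_\ell J_\ell=0$ with $J_\ell\sim r^\ell$ at $0$ is positive and nondecreasing, by the maximum principle. The function $Z=rJ_\ell'/J_\ell\ge0$ satisfies
$$A(rZ'+Z^2-Z)+(m-1+rA')Z=(m-1)\gamma_\ell .$$
For large $r$ this gives $Z'\le-cr$ where $Z\ge\gamma_\ell+\varepsilon$, and $Z'\ge cr$ where $Z\le\gamma_\ell-\varepsilon$. So $Z\to\gamma_\ell$. In an element of the kernel, the components with $\gamma_\ell>b$ therefore vanish by the growth bound. The others vanish by the condition at the origin.

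*Surjectivity.* Let $f\in\Sigma^{b-2}$. We first find a smooth solution with
$$\|\Delta_{\mathbb S}^k\phi(r,\cdot)\|_{L^2}\le C_k(1+r)^b\qquad\text{for all }k.\tag{3.4}$$

Consider one of the finitely many components with $\gamma_\ell<b$. Solve the Dirichlet problem on the unit ball, continue by the ODE, and subtract a multiple of $J_\ell$ to meet the condition at the origin. By (3.3), for large $r_0$ and $C$ the function $W=Cr^b\pm\phi$ has $W,W'>0$ at $r_0$ and $\Lambda_\ell W>0$ on $[r_0,\infty)$. Then $W'$ has no first zero, so $|\phi|\le Cr^b$.

For the rest of $f$, let $\ell$ be the first degree with $\gamma_\ell>b$, and let $\phi_R$ solve the Dirichlet problem on $B_R$ with zero boundary values. The norm $F(r)=\|\phi_R(r,\cdot)\|_{L^2}$ vanishes at $0$ and $R$. Where it is positive, it satisfies $\Lambda_\ell F\ge-C(1+r)^{b-2}$. By (3.3), $\Lambda_\ell(r^b+C')\le-c(1+r)^{b-2}$ on $(0,\infty)$ for large $C'$. Hence $F\le C(1+r)^b$, independently of $R$. The same applies to $\Delta^k_{\mathbb S}\phi_R$. Letting $R\to\infty$ and using interior estimates gives (3.4).

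It remains to bound the radial derivatives for large $r$. Dividing the equation by $A'+(m-1)/r$ gives
$$a\phi_{rr}+\phi_r=\tilde a\,(f-r^{-2}\Delta_{\mathbb S}\phi),$$
with positive symbols $a\simeq r^{-1}$ and $\tilde a\simeq r$. Suppose that $\partial_r^i\Delta^k_{\mathbb S}\phi=O(r^{b-i})$ for all $i\le j$ and all $k$. Differentiating $j$ times shows that $\psi=\partial_r^{j+1}\Delta_{\mathbb S}^k\phi$ satisfies
$$a\psi_r+(1+ja')\psi=O(r^{b-j-1}).$$
An integrating factor gives $\psi=O(r^{b-j-1})$. By induction, $\phi\in\Sigma^b_0$. ∎

### 3.2. Solving to infinite order

Use Fermi coordinates $(x,y)$ over a relatively compact neighbourhood of $D$, and put $P=\lambda\nabla h(x)$ for $0<\lambda\le1$.

Say that $f$, depending on $\lambda$, lies in $\mathcal A^a$ if it is smooth on some region $\{0<\rho<\rho_0\}$ and satisfies there
$$|\partial_x^\alpha\partial_y^{\alpha'} f|\le C_{\alpha,\alpha',\varepsilon}\,\rho^{\,a-|\alpha'|-\varepsilon}\qquad\text{for all }\alpha,\alpha'\text{ and }\varepsilon>0.$$
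The constants and $\rho_0$ must be independent of $\lambda$. The definition does not depend on the normal frame, and $\mathcal A^a\mathcal A^b\subset\mathcal A^{a+b}$.

Admissibility gives $P\in\mathcal A^1$. If $\xi\in\mathcal A^1$ is a vector with $|\xi|\simeq\rho$, then smooth homogeneous functions of $\xi$ of degree $a$ lie in $\mathcal A^a$. Also $\log\rho\in\mathcal A^0$, so $v\in\mathcal A^2$.

Fix a cutoff $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Then $\chi(\rho/\delta)\in\mathcal A^0$ uniformly in $\delta$. Let $L$ act as $L_{p(x)}$ in each fibre.

**Lemma 3.3.** *If $a\ge3$ and $f\in\mathcal A^{a-2}$, there is $\phi\in\mathcal A^a$ with $L\phi=f$ for small $\rho$. Each seminorm of $\phi$ is bounded by a constant times finitely many seminorms of $f$.*

*Proof.* Cut $f$ off so that it vanishes for $\rho\ge\rho_0/2$. For $\delta>0$, replace $p$ by $(p^2+\delta^2)^{1/2}$, $\rho$ by $(\rho^2+\delta^2)^{1/2}$, and $f$ by $(1-\chi(\rho/\delta))f$. The estimates for $f$ and for the coefficients of $L$ persist, uniformly in $\delta$.

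For all $b<a$ close to $a$, the conditions at the origin in $\Sigma_0^b$ are the same. So the inverses in Lemma 3.2 agree on compactly supported functions. Rescale by $p$ and apply this inverse in each fibre. It commutes with rotations, so it defines a smooth function $\phi$ on the normal bundle, with $\partial_x^\alpha\phi(x,\cdot)\in\Sigma_0^b$.

By scaling, for $\psi\in\Sigma_0^b$ each seminorm $\sup\rho^{|\alpha'|-b}|\partial_y^{\alpha'}\psi|$ is bounded by finitely many of the corresponding seminorms of order $b-2$ of $L_p\psi$, uniformly in $p$. Apply this inductively to
$$L\,\partial_x^\alpha\phi=\partial_x^\alpha f-[\partial_x^\alpha,L]\phi .$$
The $x$-derivatives of the coefficients cost an arbitrarily small power of $\rho$ where $\rho\le1$, and nothing where $\rho\ge1$. The loss is absorbed by using the previous estimates with a slightly larger $b<a$. We obtain all the required bounds uniformly in $\delta$ and $\lambda$. Now let $\delta\to0$ along a subsequence. ∎

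*Proof of Theorem 3.1.* Put $u_0=\lambda h+v$. For $w\in\mathcal A^3$,
$$\nabla(u_0+w)=(P,\nabla_yv)+\mathcal A^2,\qquad \nabla^2(u_0+w)=D_y^2v+\mathcal A^1 .$$
In particular $|\nabla(u_0+w)|\simeq\rho$ for small $\rho$. The metric coefficients differ from their values at $y=0$ by elements of $\mathcal A^1$. Hence (3.1) gives $E(u_0+w)\in\mathcal A^1$.

For $\phi\in\mathcal A^a$ with $a\ge3$, we have $\nabla\phi=\nabla_y\phi+\mathcal A^a$ and $\nabla^2\phi=D^2_y\phi+\mathcal A^{a-1}$. Integrating the linearization of $E$ along $u_0+w+s\phi$, $0\le s\le1$, gives
$$E(u_0+w+\phi)-E(u_0+w)-L\phi\in\mathcal A^{a-1}.\tag{3.5}$$

By Lemma 3.3 and (3.5) we can successively choose $w_j\in\mathcal A^{j+2}$ with $E(u_0+w_1+\dots+w_j)\in\mathcal A^{j+1}$. If $\rho_j\to0$ fast enough, the Borel sum $w=\sum_j\chi(\rho/\rho_j)w_j$ satisfies $w-\sum_{i\le j}w_i\in\mathcal A^{j+3}$ for every $j$. Put $u=u_0+w$. On one fixed region $\{0<\rho<\rho_0\}$ we then have
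$$|\nabla u|\simeq\rho,\qquad E(u)\,\nu^\flat\otimes\nu^\flat\in\bigcap_a\mathcal A^a .$$
This tensor extends smoothly by zero across $\{\rho=0\}$. Define
$$g_\lambda=g-\chi_1(x)\,\chi(\lambda^{-1/4}r)\,E(u)\,\nu^\flat\otimes\nu^\flat ,$$
where $\chi_1$ is a cutoff equal to $1$ near $D$. On the support we have $\rho\le C\lambda^{1/4}$, so $g_\lambda\to g$ in $C^\infty$.

For $r\le\lambda^{1/4}$, (3.2) gives
$$u=\lambda h-\frac{r^2}{2(m-1)}+o(\lambda+r^2).$$
Moreover $\lambda^{-1}u(x,\sqrt\lambda\,y)\to h-r^2/(2(m-1))$ locally in $C^1$. So, over a small neighbourhood of $D$, the set $\Omega=\{u\ge0\}$ is a compact smooth domain, and both cutoffs equal $1$ near it. Its boundary is a sphere if $D$ is an interval.

By Lemma 2.1, $u$ is a classical solution for $g_\lambda$, with nonzero gradient, near $\Omega$ wherever $\rho>0$. At a critical point $x_0$ of $h$, all derivatives of $h$ vanish, so
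$$u=\lambda h(x_0)-\frac{r^2}{2(m-1)}+o(|x-x_0|^2+r^2).$$
The viscosity conditions therefore hold at $x_0$, with $e$ any unit normal to $\Gamma$. Thus $u$ is the arrival time of a mean-convex flow. The flow is smooth where $\rho>0$. At $x_0$ its blow-up is the shrinking cylinder $\mathbb R^n\times\mathbb S^{m-1}$, so $x_0$ is singular. ∎

## 4. Admissible functions and the proof of Theorem A

**Lemma 4.1.** *Let $K$ lie in the interior of a compact smooth domain $D\subset\Gamma$, and let $\tau>0$ be flat on $K$. There is an $h$ as in Theorem 3.1 with $h=\tau$ and $\nabla h=0$ on $K$, whose other critical points are isolated. If $\tau$ is constant, we can arrange that $h>\tau$ at those other points.*

*Proof.* Let $\delta=\operatorname{dist}(\cdot,K)$. Let $d\simeq\delta$ be a regularized distance, with $|\nabla^kd|\le C_k\delta^{1-k}$. Write $\sigma_{\min}$ for the least singular value.

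*Step 1: a quantitative Morse function.* Embed $D$ in a Euclidean space and put $F=\log d+a\cdot x$. The integral of $|\nabla F(x)|^{-n+1/4}$ over $|a|<1$ is bounded uniformly in $x\in D\setminus K$. By Fubini's theorem we can fix $a$ such that
$$\operatorname{vol}\{|\nabla F|\le s\}\le Cs^{n-1/4}\qquad\text{for all }s>0.$$
Suppose that $|\nabla F|+\sigma_{\min}(\nabla^2F)\le s\le c\delta^2$ at a point near $K$. Then $|\nabla F|\le Cs\delta^{-3}$ on a box with sides $\sqrt s,s,\dots,s$. Thus $s^{n-1/2}\le C(s\delta^{-3})^{n-1/4}$. It follows that near $K$,
$$|\nabla F|+\sigma_{\min}(\nabla^2F)\ge c\,\delta^{12n}.$$

*Step 2: prescribing the values on $K$.* By Whitney's extension theorem, $\tau$ has a smooth extension $f$ all of whose derivatives vanish on $K$. Take $f$ constant if $\tau$ is constant.

Near $K$, put $\psi=\exp(F\kappa(-F))$. Here $\kappa\ge1$ is smooth and nondecreasing, has bounded derivatives, and tends to infinity so slowly that $|\nabla^kf|\le C_k\psi^2$ for all $k\ge1$. Such a $\kappa$ exists by a diagonal argument.

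Then $\psi=O(\delta^j)$ for every $j$. As a function of $F$, it satisfies $\psi'\ge\psi$ and $|\psi^{(k)}|\le C_k|F|^k\psi$. So near $K$, the function $h_0=f+\psi$ satisfies, for suitable exponents,
$$|\nabla h_0|+\sigma_{\min}(\nabla^2h_0)\ge c\,\delta^M\psi,\qquad|\nabla^kh_0|\le C_k\delta^{-M_k}\psi\quad(k\ge1).\tag{4.1}$$
Extend $h_0$ so that it is Morse on $D\setminus K$, positive in the interior of $D$, and decreases to $0$ without critical points in a collar of $\partial D$. If $\tau$ is constant, keep $h_0>\tau$ outside $K$ and the collar.

*Step 3: flattening the other critical points.* Let $z\notin K$ be a critical point. Put $q=h_0-h_0(z)$, and let $s$ be the distance to $z$. If $z$ is near $K$ and $M'$ is large, put $\varrho=\delta(z)^{M'}$. On $B_{4\varrho}(z)$ the function $\psi$ is comparable to $\psi(z)$, and (4.1) with Taylor's theorem gives
$$|\nabla q|\ge c\,\delta^M\psi\,s,\qquad |q-\tfrac12s\,\partial_sq|\le\tfrac18s|\nabla q|.$$
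For the finitely many remaining critical points, the same holds with some small $\varrho$. The balls $B_\varrho(z)$ are disjoint. Outside them and near $K$, (4.1) and the quantitative inverse function theorem give $|\nabla h_0|\ge c\,\delta^{M''}\psi$.

Let $\theta$ be smooth and nondecreasing, with $\theta(t)=e^{-1/t}$ near $0$ and $\theta=1$ on $[1,\infty)$. On $B_\varrho(z)$ replace $h_0$ by
$$h=h_0(z)+\theta(s/\varrho)\,q.$$
If $|\partial_sq|\ge\frac12|\nabla q|$, then $q$ and $\partial_sq$ have the same sign. Otherwise the tangential part of $\nabla q$ has length at least $\frac12|\nabla q|$. In both cases $|\nabla h|\ge\frac12\theta|\nabla q|$. Hence, on the ball,
$$|\nabla h|\ge c_\varepsilon\delta^{M+M'}\psi\,\theta^{1+\varepsilon},\qquad|\nabla^kh|\le C_{k,\varepsilon}\delta^{-M'_k}\psi\,\theta^{1-\varepsilon}.$$
Since $\psi=O(\delta^j)$ for all $j$, the function $h$ is smooth across $K$ and admissible. Its critical points and critical values are those of $h_0$. ∎

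*Proof of Theorem A.* Part (b) follows from Lemma 4.1 and Theorem 3.1. Part (a) follows in the same way with $\tau\equiv1$.

For (c), treat separately the finitely many components of $\Gamma$ that meet $K$. On a circle contained in $K$, take $h=1$. Any other component can be identified with $\mathbb R$, after deleting a point if necessary. Choose a smooth $f\ge0$ with zero set $K$ and with $f=1$ near infinity. Put
$$h'(x)=\operatorname{sgn}(\max K-x)\,e^{-1/f(x)},$$
and choose the constant of integration so that $h>0$ on $K$. Then $h$ is admissible, its critical set is $K$, and $\{h\ge0\}$ is a compact interval. Apply Theorem 3.1. ∎

Let $\zeta(s)=c\,e^{-1/(s(1-s))}$ on $(0,1)$, extended by zero and normalized to have integral $1$.

*Proof of existence in Theorem C(2).* Let $l_1\ge l_2\ge\cdots$ be the lengths of the bounded complementary intervals $I_j$ of $T$. The left endpoints of $I_1,\dots,I_j$ are $l_j$-separated. Since $T$ has upper box dimension zero, it has measure zero, and $l_j=O(j^{-k})$ for all $k$.

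For $t\in T$, put $x(t)=\sum_{I_j\subset(-\infty,t)}j^{-2}$. The compact set $K=x(T)$ has gaps $(a_j,a_j+j^{-2})$. On the convex hull of $K$, define
$$h'(x)=\sum_j l_jj^2\,\zeta\big(j^2(x-a_j)\big),\qquad h(0)=\min T .$$
To the left and right of the hull, put $h'=e^{-1/\operatorname{dist}(x,K)}$ and $h'=-e^{-1/\operatorname{dist}(x,K)}$ respectively.

The decay of $l_j$ makes $h$ smooth and admissible. Its critical set is $K$, and $h(x(t))=t$ because $T$ has measure zero. Theorem 3.1, applied to a line in $\mathbb R^3$, gives a sphere whose set of singular times is $\lambda T$. Dilating by $\lambda^{-1/2}$ gives exactly $T$, and does not increase the $C^k$ norms of the perturbation. ∎

The construction also covers noncompact $K$. The metric below is not of the warped form used in [Ts], but it is exactly Euclidean outside a thin tube.

**Proposition 4.2.** *Let $K\subset\mathbb R^n$ be nonempty and closed, let $m\ge2$, and let $\varepsilon>0$. There are a metric on $\mathbb R^{n+m}$ and an ancient noncompact mean-convex flow with first singular set $K\times\{0\}$. The metric is arbitrarily close to the Euclidean one in $C^\infty$ and equals it for $|y|\ge\varepsilon$. The flow is the round shrinking cylinder for $t\le-\varepsilon$.*

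*Proof.* Choose a smooth $f\ge0$ with zero set $K$ that tends to $0$ at infinity. By Sard's theorem there are disjoint compact intervals of positive regular values of $f$ converging to $0$. Let $\Theta_j$ rise from $0$ to $1$ on the $j$th interval, with derivative a rescaled copy of $\zeta$. The functions $\Theta_j\circ f$ are compactly supported and admissible, and their gradients have disjoint supports. If $c_j>0$ decreases fast enough, $h=\sum c_j\Theta_j\circ f$ is bounded in every $C^k$, is admissible with global constants, and has zero set $K$.

The construction of $u$ in Section 3 is now uniform in $x\in\mathbb R^n$. Put $u_c=-r^2/(2(m-1))$, so that $E(u_c)=0$. An element of $\mathcal A^a$ that tends to zero uniformly as $\lambda\to0$ does so in every seminorm, by interpolation. This applies to $E(u_0)$. By Lemma 3.3 and induction, it applies to each $w_j$ and each successive error. Hence $u\to u_c$ smoothly on $\{r_0\le r\le2r_0\}$ for each small $r_0$.

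Apply Lemma 2.1 to $u_c+\chi(r/r_0)(u-u_c)$, choosing first $r_0$ and then $\lambda$ small. The critical values of this function are nonnegative, and its critical points at level $0$ form $K\times\{0\}$. ∎

## 5. Approximation by tubes in dimension three

Fix a mean-convex flow in a Riemannian three-manifold. We use the following theorems of White [W1, W2]; see also [HH].

- The set $S$ is compact.
- Let $z_j\in S$ and $R_j\to0$, and rescale the flow parabolically by $R_j^{-1}$ about $(z_j,u(z_j))$. A subsequence converges to a flow of convex sets $K_t$ sweeping out $\mathbb R^3$. The limit, and the convergence, are smooth before the extinction time.
- Tangent flows at singular points are shrinking spheres or cylinders.

Since the $z_j$ are singular, the extinction time of the limit is $0$. So the rescaled functions $R_j^{-2}(u-u(z_j))$ converge locally uniformly to an arrival time satisfying
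$$u_\infty\le0=u_\infty(0).\tag{5.1}$$

**Lemma 5.1.** *If there are also singular points $z_j'\ne z_j$ with $d(z_j,z_j')\le CR_j$, then $u_\infty$ vanishes on a ray from the origin.*

*Proof.* Otherwise, by convexity, some $K_t$ with $t<0$ is compact. After increasing $t$ slightly, its boundary is strictly convex. For large $j$, both points are then enclosed by a small, uniformly convex component of the flow. This component shrinks smoothly to a single point [Hu], a contradiction. ∎

Fix an integer $N\ge4$. Constants may depend on $N$ and on the flow. We use coordinates $x\in\mathbb R$ and $y=re^{i\vartheta}\in\mathbb R^2$, and put $Q_s=\{|x|<s,\ r<s\}$.

### 5.1. Jacobi fields

The linearization of $E$ at the Euclidean solution $-r^2/2$ is
$$\mathcal L=\partial_x^2+L_0,\qquad L_0=r^{-1}\partial_r+r^{-2}\partial_\vartheta^2 .$$
A *Jacobi field* is a bounded solution of $\mathcal L\phi=0$ on $Q_1\cap\{r>0\}$.

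In the variable $t=-r^2/2$, solutions independent of $\vartheta$ solve the heat equation. Let $H_k(x,r)$ be the heat polynomial, homogeneous of degree $k$, with $H_k(x,0)=x^k$. Let $\mathcal J$ be the span of $1$ and of the real and imaginary parts of
$$r^{\ell^2}e^{i\ell\vartheta}H_k,\qquad \ell\ge1,\quad k\ge0,\quad \ell^2+k\le N.$$
This is a finite-dimensional space of Jacobi fields, invariant under translation in $x$.

**Lemma 5.2.** *A Jacobi field $\phi$ extends continuously to the axis. Its trace $c(x)=\phi(x,0)$ is smooth, and $\|c\|_{C^k[-1/2,1/2]}\le C_k\sup_{Q_{3/4}}|\phi|$. If $|\phi|\le1$ and $|x_*|\le\frac12$, there is $J\in\mathcal J$ with $|J|\le C$ such that, uniformly,*
$$\phi=J+\sum_{k=1}^N\frac{c^{(k)}(x_*)}{k!}H_k(x-x_*,r)+O\big((|x-x_*|+r)^{N+1}\big).$$

*Proof.* If $\phi_\ell$ is the $\ell$th Fourier coefficient in $\vartheta$, then $r^{-\ell^2}\phi_\ell$ solves the heat equation in $(x,t)$. If $F$ is the $L^2(d\vartheta)$ norm of the part with $|\ell|>N$, then $r^{-(N+1)^2}F$ is a subsolution.

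These functions grow at most like a power of $1/|t|$ as $t\uparrow0$. At a fixed distance from the sides of a rectangle, the lateral Poisson kernel and its derivatives are $O(e^{-c/s})$ in the elapsed time $s$. Hence, in the interior, the solutions are smooth up to $t=0$ with uniform estimates, and the subsolution is bounded.

Interior parabolic estimates at scale $r$ turn the bound on $F$ into a pointwise bound $O(r^{N+1})$. Taylor expansion of the remaining modes finishes the proof. ∎

### 5.2. Tubes

For small $R$, work in the metric $R^{-2}g$. Let $\gamma:[-2,2]\to X$ be a smooth unit speed curve near $S$ with a parallel normal frame. Let $(x,y)$ be its Fermi coordinates and $d_1(x)$ its curvature vector.

Let $\mathcal P_k$ consist of the real finite sums of terms $f(x)r^k(\log r)^je^{il\vartheta}$. Since
$$L_0\big(r^k(\log r)^je^{il\vartheta}\big)=r^{k-2}\big((k-l^2)(\log r)^j+j(\log r)^{j-1}\big)e^{il\vartheta},$$
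the operator $L_0$ maps $\mathcal P_k$ onto $\mathcal P_{k-2}$. Its kernel consists of the terms with $j=0$ and $k=l^2$.

Consider functions of the form
$$U=t_0-\tfrac12r^2+w_3+\dots+w_N,\qquad w_k\in\mathcal P_k .$$
Then $E(U)$ has an expansion in $\mathcal P_1,\mathcal P_2,\dots$. Its $\mathcal P_{k-2}$ term is $L_0w_k$ plus an expression in the metric and $w_3,\dots,w_{k-1}$. We call $U$ a *tube at scale $R$*, with *axis* $\gamma$, if these terms vanish for $3\le k\le N$.

A tube is uniquely determined by $\gamma$, $t_0$ and the coefficients $d_\ell(x)$ of $r^{\ell^2}e^{i\ell\vartheta}$ for $2\le\ell\le\sqrt N$, which may be chosen freely. The coefficients of $w_k$ are universal polynomials without constant term. Their variables are the $d_\ell$ with $\ell^2\le k$, the ambient curvature along $\gamma$, and a bounded number of derivatives of these. Put
$$\|d\|=\sum_{1\le\ell\le\sqrt N}\|d_\ell\|_{C^{k_\ell}[-2,2]},$$
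where the last of the orders $k_1>k_2>\cdots$, and all their gaps, are large in terms of $N$.

Suppose that $\|d\|,R\le\mu$, with $\mu$ small. Then the metric is $O(\mu)$-close to the Euclidean one in $C^{N+2}(Q_2)$, the function $U$ is $C^2$, and
$$|\partial^\alpha(U-t_0+\tfrac12r^2)|\le C\mu\,r^{5/2-|\alpha|}\quad(|\alpha|\le4),\qquad |E(U)|\le C(\|d\|+R)\,r^{N-2}.\tag{5.2}$$
Write $[U]=\sup_{Q_1}r^{2-N}|E(U)|$, computed in the tube's own coordinates.

**Lemma 5.3.** *Let $U$ be a tube with $\|d\|,R\le\mu$, where $\mu$ is small.*

*(i) For $|x_*|\le\frac34$ and $\eta\le\frac18$, the function $\eta^{-2}U(x_*+\eta x,\eta y)$ is a tube $U'$ at scale $\eta R$. It satisfies $\|d'\|\le C\eta^{1/2}\mu$ and $[U']\le\eta^{N-2}[U]$.*

*(ii) For $J\in\mathcal J$ with $|J|=O(\mu)$, there is a tube $U_J$ at scale $R$ such that*
$$|U_J-U-J|\le C\mu|J|\ \text{ on }Q_1,\qquad [U_J]\le[U]+C\mu|J| .$$
*Its data $d$ and $t_0$, its axis and its Fermi chart differ from those of $U$ by $O(|J|)$, the last two in $C^N$.*

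*Proof.* (i) The curvature $d_1$ is multiplied by $\eta$. For $\ell\ge2$, the new coefficient is
$$d_\ell'(x)=\eta^{\ell^2-2}\sum_j(\log\eta)^jf_{\ell,j}(x_*+\eta x),$$
where $f_{\ell,j}$ is the coefficient of $r^{\ell^2}(\log r)^je^{i\ell\vartheta}$ in $U$. Here $f_{\ell,0}=d_\ell$, and the other $f_{\ell,j}$ involve only $d_1,\dots,d_{\ell-1}$ and the ambient curvature. The choice of the $k_\ell$ gives the first bound. The second follows from the scale invariance of $E$.

(ii) Write $J=a+\xi(x)\cdot y+J'$, with $J'\in\mathcal P_3+\dots+\mathcal P_N$. Change the data as follows:

- add $a$ to $t_0$;
- move $\gamma(0)$ by $\xi(0)$, tilt the initial frame by $\xi'(0)$, and add $\xi''$ to $d_1$;
- for $\ell\ge2$, add the corresponding coefficient of $J'$ to $d_\ell$.

Call the resulting tube $U_J$. Its chart is obtained by solving ODEs, and its coefficients are the polynomials described above. Also, $|\nabla U_J|^2E(U_J)$ is a polynomial in derivatives of $U_J$ and of the metric and its inverse, and its terms of order at most $N$ in $r$ cancel identically.

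Consequently $U_J$, in the old chart, and $r^{2-N}E(U_J)$, in the new chart, are $C^2$ functions of $J$ with values in $L^\infty(Q_1)$. Their derivatives in $J$ differ by $O(\mu)$ from the values at $J=0$, $d=0$ in Euclidean space. It remains to compute those values.

There the axis varies by $\xi$. So the first variation is $\dot U=a+\xi\cdot y+\dot w$, with $\dot w\in\mathcal P_3+\dots+\mathcal P_N$, and $\mathcal L\dot U$ has no terms of order at most $N-2$. A lowest nonzero term of $\dot U-J$ would lie in the kernel of $L_0$. This is impossible, because $\dot U$ and $J$ have the same free coefficients. Hence $\dot U=J$, and the first variation of $E$ is $\mathcal LJ=0$. ∎

### 5.3. Compactness and the one-step estimate

A *$\mu$-approximation centred at $z\in S$* is a triple $(U,R,\varepsilon)$, where $U$ is a tube at scale $R$ and $\varepsilon>0$, such that
$$x(z)=0,\quad r(z)\le\tfrac12,\qquad \|d\|,R,\varepsilon\le\mu,\qquad \sup_{Q_1}|R^{-2}u-U|\le\varepsilon,\qquad[U]\le\sqrt\mu\,\varepsilon .$$
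By (5.1) and (5.2), every singular point in $Q_1$ has $r=o(1)$ as $\mu\to0$.

**Lemma 5.4.** *Let $(U_j,R_j,\varepsilon_j)$ be $\mu_j$-approximations with $\mu_j\to0$. A subsequence of $\phi_j=(R_j^{-2}u-U_j)/\varepsilon_j$ converges to a Jacobi field $\phi$, locally uniformly in $Q_1$, including the axis.*

*Proof.* Subtract $t_0$ from both functions, and write $u_j$ for the resulting rescaled arrival time. By White's theorems and (5.2), both $u_j$ and $U_j$ converge to $-r^2/2$ in $C^4_{\rm loc}$ away from the axis.

There, write their level sets as radial graphs over $(x,\vartheta,t)$. The two graph functions solve the same uniformly parabolic quasilinear equation, up to an error $o(\varepsilon_j)$. Their difference divided by $\varepsilon_j$ is locally bounded. It solves a linear parabolic equation whose coefficients converge and whose right side tends to zero. Interior $W^{2,1}_p$ estimates give subsequential convergence of $\phi_j$, away from the axis, to a Jacobi field $\phi$ with $|\phi|\le1$. Let $c$ be its trace.

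To reach a point of the axis, translate it to $x=0$. Fix a small $s>0$ and a small absolute constant $\kappa$. Put
$$b=\frac{2\varepsilon_j}{\kappa s^2},\qquad\sigma=(r^2+2b^2)^{1/2},\qquad\theta=\frac b\sigma,\qquad \Psi=b\sigma-\kappa bx^2,\qquad V_\pm=U_j\pm\Psi .$$
We claim that for large $j$, the quantity (2.1) is positive for $V_+$ and negative for $V_-$ throughout $Q_s$, for every allowed $e$.

Let $\Pi$ be the projection onto the $y$-plane. Then $\nabla U_j=-y+o(r)$ and $\nabla^2U_j=-\Pi+o(1)$. Also $b/2\le\theta\le2^{-1/2}$, and
$$\nabla\Psi=\theta y+O(\kappa b),\qquad\nabla^2\Psi=\theta\,e_\vartheta\otimes e_\vartheta+2\theta^3e_r\otimes e_r+O(\kappa b).$$

If $r\le\sqrt\kappa\,b$, then $\nabla^2V_\pm=-(1\mp2^{-1/2})\Pi+O(\kappa)$. So (2.1) is at least $\sqrt2-1-O(\kappa)$ for $V_+$, and at most $-2^{-1/2}+O(\kappa)$ for $V_-$.

If $r\ge\sqrt\kappa\,b$, then $\nabla V_\pm=(1\mp\theta)\nabla U_j+O(\kappa b)$. The unit normals of $V_\pm$ and $U_j$ therefore differ by $O(\kappa b/r)=O(\sqrt\kappa\,\theta)$. Since $E(U_j)=o(\varepsilon_j)=o(\theta)$, we get $E(V_\pm)=\pm\theta(1+O(\sqrt\kappa))$. This proves the claim.

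It follows that $u_j-V_-$ has no interior maximum, and $u_j-V_+$ has no interior minimum, on $\{|x|\le s,\ r\le s'\}$ for $0<s'<s$. Using $|\phi_j|\le1$ on the ends, we obtain on this set
$$|\phi_j-c(0)|\le\sup_{|x|\le s,\ r=s'}|\phi_j-c(0)|+\frac{2x^2}{s^2}+\frac{2(s'^2+2b^2)^{1/2}}{\kappa s^2}.$$
Restrict to $|x|\le s'$. Let $j\to\infty$, then $s'\to0$, then $s\to0$. Since $\phi$ is continuous, this proves uniform convergence near the axis. ∎

In particular, given $\eta$, every $\mu$-approximation with $\mu$ small enough admits a Jacobi field $\phi$ with
$$|\phi|\le1,\qquad|R^{-2}u-U-\varepsilon\phi|\le\eta^{N+1}\varepsilon\ \text{ on }Q_{3/4}.\tag{5.3}$$

**Lemma 5.5.** *Let $\eta$ be small, and let $\mu$ be small depending on $\eta$. Let $(U,R,\varepsilon)$ be a $\mu$-approximation, let $\phi$ satisfy (5.3) and have trace $c$, and let $z\in S\cap Q_{1/2}$. Put*
$$H=\sum_{k=1}^N\eta^{k-2}\,\frac{c^{(k)}(x(z))}{k!}\,H_k .$$
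*There is a tube $U'$ at scale $\eta R$ such that, in its coordinates,*
$$|(\eta R)^{-2}u-U'-\varepsilon H|\le\eta^{N-2}\varepsilon\quad\text{on }Q_1 .$$
*The triple $(U',\eta R,\varepsilon')$ is a $\mu$-approximation centred at $z$ whenever*
$$\big(\sup_{Q_1}|H|+2\eta^{N-2}\big)\varepsilon\le\varepsilon'\le\mu .$$
*Measured at scale $R$, the axes (in $C^N$) and the constants $t_0$ of $U$ and $U'$ differ by $O(\varepsilon)$.*

*Proof.* Take $J$ from Lemma 5.2 at $x(z)$. Form $U_{\varepsilon J}$, and rescale it by $\eta$ about the point of its axis with the same axial coordinate as $z$.

Before rescaling, the error on the small cylinder is at most $C(\eta^{N+1}+\mu)\varepsilon$. This follows from (5.3), Lemma 5.2 and Lemma 5.3(ii), since the coordinates change by $O(\varepsilon)$. Multiplying by $\eta^{-2}$ gives the stated estimate.

Lemma 5.3 also gives $\|d'\|\le C\eta^{1/2}\mu\le\mu$ and
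$$[U']\le(\sqrt\mu+C\mu)\eta^{N-2}\varepsilon\le\sqrt\mu\,\varepsilon'.$$
Finally, $r(z)=o(1)$ at scale $R$, so $r(z)\le\frac12$ at scale $\eta R$. ∎

## 6. Proof of Theorem B

### 6.1. Singular points are zeros of $c'$, with multiplicity

**Lemma 6.1.** *Let $1\le q\le N-2$. In Lemma 5.4, suppose that $\phi_j\to\phi$ and that there are sets $F_j$ of $q$ distinct singular points converging to $(x_*,0)$, where $|x_*|<\frac12$. Then the trace of $\phi$ satisfies $c'(x_*)=\dots=c^{(q)}(x_*)=0$.*

*Proof.* We use induction on $q$. Let $\mathcal H$ be the compact set of $P\in\operatorname{span}(H_1,\dots,H_q)$ with $\sup_{Q_1}|P|=\frac12$. Their traces are nonconstant polynomials of degree at most $q$. By compactness, Lemma 5.2 and Rolle's theorem, we can fix $\delta>0$ such that the following hold for every $P\in\mathcal H$.

(a) The trace of $P$ oscillates by at least $10\delta$ on each of $[-\frac12,0]$ and $[0,\frac12]$.

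(b) If a Jacobi field is within $2\delta$ of $P$ on $Q_{3/4}$, its trace $\tilde c$ satisfies $\sum_{k=1}^q|\tilde c^{(k)}(0)|\ge\delta$. Moreover $\tilde c'$ has at most $q-1$ zeros in $[-\frac12,\frac12]$, counted with multiplicity.

Call an approximation *polynomial* if $|R^{-2}u-U-\varepsilon P|\le\delta\varepsilon$ on $Q_1$ for some $P\in\mathcal H$. We have $U\le t_0-r^2/4$ and $P(x,r)=P(x,0)+O(r^2)$. So a polynomial approximation with small $\mu$ satisfies
$$\Big|\sup_{|y|<1}R^{-2}u(x,y)-t_0-\varepsilon P(x,0)\Big|\le\delta\varepsilon\qquad(|x|<1).\tag{6.1}$$

Suppose that the conclusion fails. Choose $\delta'\in(0,\delta)$ with $\sum_{k=1}^q|c^{(k)}(x_*)|>\delta'$.

*Polynomial approximations persist.* Consider any application of Lemma 5.5 in which the trace satisfies $\sum_{k=1}^q|c^{(k)}(x(z))|\ge\delta'$. The part of $H$ of degree at most $q$ has supremum norm $M$, where
$$C^{-1}\delta'\eta^{q-2}\le M\le C\eta^{-1}.$$
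The rest of $H$ is $O(\eta^{q-1})$. Fix $\eta$ small in terms of $\delta$ and $\delta'$. Then $\varepsilon'=2M\varepsilon$ gives a polynomial $\mu$-approximation, provided $\varepsilon\le\eta^2\mu$.

Fix a small $\mu$ and points $z_j\in F_j$. For large $j$, this step applies to the given approximation at $z_j$. By (b) and (5.3), it can be repeated at $z_j$ as long as $\varepsilon\le\eta^2\mu$.

*The case $q=1$.* Here $\varepsilon$ at least doubles at each step. So we reach a polynomial approximation with $\varepsilon\ge\eta^2\mu$ at a scale $R\le R_j$. Since $P=\pm x/2$, (6.1) shows that $R^{-2}(u-u(z_j))\ge(\frac14-2\delta)\eta^2\mu$ somewhere in $Q_1$. As $j\to\infty$, this contradicts (5.1).

*The case $q\ge2$.* We first show that $\varepsilon\to0$ along any sequence of polynomial $\mu$-approximations that have $R\to0$ and contain two singular points in $Q_1$.

By Lemma 5.1, the limit arrival time attains its maximum along a ray from the centre $z$. While it stays in $Q_1$, this ray lies in $\{r\le C\sqrt\mu\}$. Hence it crosses every slice $\{x=\text{const}\}$ over $[0,\frac12]$, or every slice over $[-\frac12,0]$. On those slices the supremum in (6.1) equals $R^{-2}u(z)+o(1)$. By (a), $8\delta\varepsilon=o(1)$.

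Thus, for large $j$, the bound on $\varepsilon$ never interrupts the iteration while $F_j\subset Q_1$. Stop at the first scale $R$ with $F_j\not\subset B_{\eta R/4}(z_j)$. At this scale $F_j\subset B_{R/4}(z_j)\subset Q_{1/3}$.

Now let $\mu\to0$, taking $j$ large for each $\mu$, and apply Lemma 5.4 to the final approximations. The limit is within $\delta$ of an element of $\mathcal H$. The $q$ points converge to at least two distinct points of the axis, so each limit point receives fewer than $q$ of them. By the induction hypothesis, the derivative of the trace has at least $q$ zeros, counted with multiplicity. This contradicts (b). ∎

**Corollary 6.2.** *Let $\eta$ be small, and then let $\mu$ be small. Let $(U,R,\varepsilon)$ be a $\mu$-approximation and let $z\in S\cap Q_{1/4}$. Suppose that $B_{\eta R}(z)$ contains at least $q$ singular points, where $1\le q\le N-2$. Then, for a suitable $\phi$, Lemma 5.5 applies with $\varepsilon'=\eta^{q-3/2}\varepsilon$, provided this is at most $\mu$.*

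*Proof.* Otherwise take counterexamples with $\mu\to0$. Pass to a limit $\phi$, with $x(z)\to x_*$. By Lemma 6.1, $c'$ has at least $q$ zeros in $[x_*-\eta,x_*+\eta]$, counted with multiplicity. By Rolle's theorem, $|c^{(k)}|\le C\eta^{q+1-k}$ on this interval for $1\le k\le q+1$. So with this $\phi$,
$$\sup_{Q_1}|H|+2\eta^{N-2}\le C\eta^{q-1}\le\eta^{q-3/2},$$
a contradiction. ∎

### 6.2. Divided differences

**Proposition 6.3.** *Let $z_0$ be a non-isolated point of $S$, and let $k\ge3$. There are a closed ball $B$ about $z_0$, smooth coordinates $(x,y)$ and a constant $C$ with the following properties.*

*(i) $S\cap B$ is the graph of a Lipschitz function $y=Y(x)$ over a compact subset of $\mathbb R$.*

*(ii) For every set $F\subset S\cap B$ of $k$ points, the divided difference $[F]Y$ of order $k-1$ satisfies $|[F]Y|\le C$.*

*(iii) For every such $F$, $\operatorname{osc}_Fu\le C(\operatorname{diam}F)^k$.*

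*Proof.* Take $N=k+2$, and fix $\eta$ and a small $\mu$ as in Corollary 6.2. By Lemma 5.1, any tangent flow at $z_0$ is a cylinder. Take a tube with $d=0$ about the geodesic in the direction of its axis. By (5.2), at a suitable small scale this gives a $\mu$-approximation centred at $z_0$ with $\varepsilon=\eta\mu$.

Normalize that scale to $1$, use the Fermi coordinates of this tube, and let $B$ have radius $1/(20k)$. Fix a set $F\subset S\cap B$ of $k$ points.

*A tree of approximations.* The *clusters of level $i$* are the classes of the equivalence relation on $F$ generated by $d(z,z')\le\eta^i/(10k)$. They form a tree with root $F$. Clusters at different levels count as different vertices. A cluster $G$ of level $i$ has diameter at most $R_G/10$, where $R_G=\eta^i$. Write $G^-$ for its parent.

Starting from the root, Corollary 6.2 assigns to $G$ an approximation at scale $R_G$, centred at a point of $G$, with
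$$\varepsilon_G=\eta^{\#G-3/2}\,\varepsilon_{G^-}.$$
Along a branch, $\varepsilon_G$ decreases geometrically while $\#G\ge2$, and increases geometrically afterwards. End each branch at the last level with $\varepsilon_G\le\mu$. The leaves are then singletons with $\varepsilon_G\ge\sqrt\eta\,\mu$. Along every branch, $\sum\varepsilon_G\le C\mu$, with $C$ independent of $\mu$.

Let $q=\#G$. Suppose that $z'\in F\setminus G$ last belongs to an ancestor of $G$ at level $j$. Then $z'$ contributes the factor $\eta^j$ to $\varepsilon_G$, and $d(z',G)\ge\eta^{j+1}/(10k)$. Therefore
$$\varepsilon_G\le CR_G^{\,q-3/2}\prod_{z'\in F\setminus G}d(z',G).\tag{6.2}$$

*Proof of (i).* By Lemma 5.5 and the bound on $\sum\varepsilon_G$, the axis assigned to $G$ is a graph $y=c_G(x)$ of slope $O(\mu)$. For the root, $c_F=0$. Within distance $R_G/2$ of $x(G)$, the difference $f_G=c_G-c_{G^-}$ satisfies
$$|f_G^{(l)}|\le C\varepsilon_GR_G^{1-l}\qquad(0\le l\le k-1).\tag{6.3}$$

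Let $z\ne z'$ be points of $F$, and let $G$ be their last common cluster. Both points are within $o(1)R_G$ of its axis as $\mu\to0$, and $d(z,z')\ge\eta R_G/(10k)$. So if $\mu$ was chosen small enough,
$$|x(z)-x(z')|\ge\tfrac12d(z,z').\tag{6.4}$$
Since $S\cap B$ is infinite, any two of its points lie in some such $F$. This proves (i). From now on, constants may depend on $\mu$.

*Proof of (ii).* At a leaf $G=\{z\}$, add the constant $y(z)-c_G(x(z))$ to $f_G$. This constant is $O(R_G)=O(\varepsilon_GR_G)$, so (6.3) still holds. Now $Y=\sum_Gf_G1_G$ on $F$, the sum being over all vertices other than the root.

The explicit formula for divided differences gives
$$[F](f_G1_G)=[G](f_G/\pi_G),\qquad\pi_G(x)=\prod_{z'\in F\setminus G}\big(x-x(z')\big).$$
Multiply $f_G/\pi_G$ by a cutoff at scale $R_G$ that equals $1$ on $x(G)$ and is supported within $R_G/(40k)$ of it. On the support, (6.4) gives $|x-x(z')|\ge C^{-1}\max(R_G,d(z',G))$ for $z'\in F\setminus G$.

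A divided difference of order $q-1$ is bounded by the supremum of the $(q-1)$th derivative. Hence (6.3) and (6.2) give
$$|[F](f_G1_G)|\le\frac{C\varepsilon_GR_G^{\,2-q}}{\prod_{z'\in F\setminus G}d(z',G)}\le CR_G^{1/2}.$$
There are at most $k$ clusters at each level, so summing proves (ii).

*Proof of (iii).* Let $t_G=R_G^2t_0$ be the unscaled time of the tube assigned to $G$. Then $|t_G-t_{G^-}|\le C\varepsilon_GR_G^2$. At a leaf $G=\{z\}$,
$$|u(z)-t_G|\le CR_G^2\le C\varepsilon_GR_G^2.$$
The quantity $\varepsilon_GR_G^2$ decreases geometrically along every branch.

Let $i$ be the last level at which $F$ is a single cluster, so that $\eta^i\le C\operatorname{diam}F$. Summing along the branches from that level gives $\operatorname{osc}_Fu\le C\eta^{i(k+1/2)}$, which proves (iii). ∎

### 6.3. Conclusion

*The singular times.* Fix $k\ge3$. Since $S$ is compact, it is covered by finitely many balls from Proposition 6.3 together with finitely many points. By (i), the part of $S$ in each ball is a union of $O(1/s)$ sets of diameter at most $s$. By (iii), each of these sets either has fewer than $k$ points or is mapped by $u$ into an interval of length $Cs^k$.

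So $T$ is covered by $O(1/s)$ intervals of length $Cs^k$. Its upper box dimension is at most $1/k$ for every $k$, and hence is zero.

*Local smoothness.* Whitney [Wh] proved that a function on a closed subset of $\mathbb R$ has a $C^l$ extension if its divided differences of order $l$ converge whenever the nodes converge to a common point. Bounded differences of order $l+1$ imply this condition. So by Proposition 6.3, for every $l$ the set $S$ lies on a $C^l$ curve near each of its points.

Fix one representation $S\cap B=\operatorname{graph}Y$ over a compact set $\Xi\subset\mathbb R$. At accumulation points, the $C^l$ curves are graphs over $x$, because $Y$ is Lipschitz. A partition of unity gives an extension $Y_l\in C_c^l(\mathbb R)$ of $Y$ for every $l$.

In one variable this implies that $Y$ has a $C^\infty$ extension [Me]. We recall the argument. The function $Y_{l+1}-Y_l$ vanishes on $\Xi$. By Rolle's theorem, its derivatives up to order $l$ vanish at the accumulation points of $\Xi$. Cut it off near those points, mollify, and correct the values at the finitely many remaining points of $\Xi$. This gives a smooth $Z_l$ vanishing on $\Xi$ with $\|Y_{l+1}-Y_l-Z_l\|_{C^l}\le2^{-l}$. Then
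$$Y_1+\sum_{l\ge1}(Y_{l+1}-Y_l-Z_l)$$
is a smooth extension of $Y$.

*A global curve.* We have shown that $S$ lies locally on $C^\infty$ curves. Each component of $S$ is therefore a point, a smooth arc or a smooth circle. Near a component, $S$ lies on a single embedded smooth curve; for an arc, prolong it by the local curves at its endpoints.

A component of a compact set has arbitrarily small relatively open and closed neighbourhoods. So $S$ is a finite disjoint union of compact pieces, each lying on such a curve. Restricting these curves to disjoint neighbourhoods of the pieces proves Theorem B. ∎

*Proof of Theorem C.* Part (1) follows from Theorem B and from Theorem A(a),(c) with $n=1$ and $m=2$. In part (2), necessity is Theorem B, and existence was proved in Section 4. ∎
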